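\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\DD{\mathbb{D}}
\def\rd{{\rm d}}
\def\dbar{\overline{\partial}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\Hess}{Hess}

\title{A note on symplectic structures on double branched covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed almost complex manifold of dimension $2n\ge 8$ with a class $a\in H^2(X;\Z)$ satisfying $a^n>0$ has a double branched cover that is symplectic in the class $a$. In dimensions $4$ and $6$ this holds up to connected sums with $S^n\times S^n$. It follows that the rational cohomology ring of a closed symplectic manifold is subject only to the obvious constraints outside the middle degree. We also determine the fundamental groups of symplectically aspherical manifolds in each dimension.
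\end{abstract}

\maketitle

\section{Introduction}

A contact manifold can have no symplectic filling, an essentially unique one, or a great many. Examples with infinitely many Weinstein fillings were found by Ozbagci and Stipsicz \cite{OS} in dimension $3$, by Oba \cite{Oba} in dimensions $4n-1$, and by Zhou \cite{Zhou} in every odd dimension greater than $1$. Such examples lead one to ask which topological fillings of a contact manifold can be made symplectic. If the contact structure may move in its homotopy class, the question is answered for Weinstein fillings of dimension at least $6$ by Eliashberg's $h$-principle \cite{CE} and the work of Bowden, Crowley and Stipsicz \cite{BCS}. For a fixed contact structure it is much harder, because it contains the existence problem for closed symplectic manifolds. Indeed, by Donaldson \cite{Don} and Giroux \cite{Gir}, a closed integral symplectic manifold is a Weinstein filling of a Boothby--Wang bundle, capped off by a disc bundle.

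Thurston \cite{Thu} conjectured that a closed almost complex $2n$-manifold $X$ with a class $a\in H^2(X;\R)$ such that $a^n>0$ has a symplectic form realizing these data. Taubes \cite{Tau} disproved this in dimension $4$. In higher dimensions it is, to our knowledge, open; see \cite{Eli} and \cite[Chapter 14]{MS}. The closest general results that we know are the following. Gompf \cite{Gom95} realized every finitely presented group as the fundamental group of a closed symplectic manifold. Eliashberg and Murphy \cite{EM} constructed a symplectic form with one conical singularity on the connected sum of $X$ with a closed symplectic manifold. Fine and Panov \cite{FP} showed that every closed oriented manifold of even dimension is the target of a map of positive degree from a symplectic manifold. In their theorem the degree is not controlled, and the symplectic class is not pulled back from the target.

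In this note, we prove Thurston's conjecture for integral classes up to a double branched cover. Recall that a map is \emph{$n$-connected} if it is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$.

\begin{theorem}\label{thm:main}
Let $X$ be a closed connected almost complex manifold of dimension $2n$, and let $a\in H^2(X;\Z)$ satisfy $\langle a^n,[X]\rangle>0$.
\begin{enumerate}[(1)]
\item Suppose $n\ge 4$. For every sufficiently large $k$, there is an $n$-connected double cover $\pi:\widetilde X\to X$, branched along a smooth submanifold Poincar\'e dual to $2ka$, such that $\widetilde X$ carries a symplectic form $\omega$ with
$$[\omega]=\pi^*a,\qquad c_1(\omega)=\pi^*(c_1(X)-ka).$$
\item If $n=3$, the same holds after replacing $X$ by $X\#r(S^3\times S^3)$ for some $r$.
\item If $n=2$, then after replacing $X$ by $X\#r(S^2\times S^2)$ for some $r$, there are such covers of the form $M\#r'(S^2\times S^2)$, where $M$ carries a symplectic form with the classes above. Here a stable complex structure on $X$ is enough.
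\end{enumerate}
\end{theorem}

In (1), the stable complex structure of $\omega$ is the one that the cover would have if $X$ were projective and $a$ ample. We do not prove that $X$ itself is symplectic. The proof does show, for $n\ge 4$, that $X$ has a symplectic form in the class $a$ with a single conical singularity, with no need for a symplectic summand.

Since the covers are highly connected, we obtain the following extension of Gompf's theorem from $\pi_1$ to the whole homotopy type below the middle dimension. It also prescribes the symplectic class and, up to a multiple, the fundamental class.

\begin{theorem}\label{thm:homotopy}
Let $K$ be a finite connected complex and $n\ge 2$. Suppose $a\in H^2(K;\Q)$ and $z\in H_{2n}(K;\Q)$ satisfy $\langle a^n,z\rangle>0$. Then there are a closed symplectic $2n$-manifold $(M,\omega)$ and an $n$-connected map $\varphi:M\to K$ such that $[\omega]=\varphi^*a$ and $\varphi_*[M]$ is a positive multiple of $z$.
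\end{theorem}

\begin{corollary}\label{cor}
Let $n\ge 2$.
\begin{enumerate}[(1)]
\item Let $A$ be the rational cohomology ring of a closed connected oriented $2n$-manifold, or any rational Poincar\'e duality algebra of formal dimension $2n$ with $A^0=\Q$ and $A^1=0$. Let $a\in A^2$ satisfy $a^n\ne 0$. Then there are a closed symplectic $2n$-manifold $(M,\omega)$ and an injective ring homomorphism $A\to H^*(M;\Q)$ that sends $a$ to $[\omega]$ and is bijective in every degree other than $n$.
\item Any non-negative integers $b_1,\ldots,b_{n-1}$ with $b_i\ge 1$ for even $i$ are Betti numbers of a closed connected symplectic $2n$-manifold.
\item A finitely presented group $G$ is the fundamental group of a closed symplectic $2n$-manifold with $\omega|_{\pi_2}=0$ if and only if $a^n\neq 0$ for some $a\in H^2(G;\R)$.
\end{enumerate}
\end{corollary}

Part (3) answers the realization problem studied in \cite{IKRT}.

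Our strategy is an induction on the dimension. Suppose that $X$ contains a submanifold of codimension $2$, dual to a multiple of $a$, which is symplectic. Its complement is a formal filling of a Boothby--Wang bundle. By \cite{EM}, this filling can be made symplectic after removing a ball, at the cost of an overtwisted concave boundary. A Legendrian surgery makes that boundary fillable, as in the constructions of caps in \cite{EH,CoE,Laz}. To perform the surgery inside $X$ we would need an embedded Lagrangian disc, and the $h$-principle gives only an immersed one. We therefore pass to a double cover branched along a Donaldson hypersurface, as in \cite{Gom98}, choosing the hypersurface so that the cover separates the double points. This uses sections concentrated along Lagrangians, an idea of Auroux, Gayet and Mohsen \cite{AGM}. The cover has two concave boundary components, so we use two discs and lift them to different sheets. Finally, the same argument applies to cyclic covers of high degree. Applied to a submanifold of $X$ of codimension $2$, these produce the symplectic submanifold with which we started.

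The argument leaves two natural questions.

\begin{question}
Does Theorem \ref{thm:main}(2) hold with $r=0$?
\end{question}

Our covers have very negative first Chern class, so they say nothing about monotone manifolds.

\begin{question}
Suppose $n\ge 3$ and $a=c_1(X)$. Is there a map $\varphi:M\to X$ of positive degree from a closed symplectic manifold with $[\omega]=c_1(\omega)=\varphi^*a$?
\end{question}

\section{Proof}

A \emph{formal manifold} is a closed connected stably complex $2n$-manifold $X$ with a Hermitian line bundle $L$ whose class $a=c_1(L)$ satisfies $\langle a^n,[X]\rangle>0$. A symplectic form on $X$ is \emph{compatible} if it represents $a$ and induces the given stable complex structure. In a connected sum $X\#(S^p\times S^{2n-p})$, the summand is always stably framed and $L$ is trivial on it. A \emph{stabilization} of $X$ is a sum $X\#r(S^n\times S^n)$. Recall that $\pi_i(SO/U)$ is $\Z$ for $i=2,6$ and vanishes for the other $i\le 6$. So a stable complex structure on a closed $4$-manifold is determined by its restriction to the $2$-skeleton. On a closed $6$-manifold it is determined by this restriction and $c_3$, and $c_3$ can be changed by any even number inside a ball.

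Let $E$ be a compact connected stably complex $2n$-manifold whose boundary, possibly empty, carries contact structures inducing the same stable complex structure. The fiber of $SO(2n)/U(n)\to SO/U$ is $(2n-2)$-connected and has $\pi_{2n-1}=\Z$. Hence there is a single obstruction $\delta(E)\in\Z$ to realizing the stable structure by an almost complex structure that agrees with the contact structures along $\partial E$. It is additive under gluing along boundary components. For closed $E$ it equals $\frac12(\chi(E)-c_n[E])$, and in general
\begin{equation}\label{eq:defect}
\delta\big(E\#(S^p\times S^{2n-p})\big)=\delta(E)+(-1)^p .
\end{equation}

A \emph{hypersurface of degree $d>0$} in a formal manifold $X$ is a connected transverse zero set $D$ of a section of $L^d$. It is a formal manifold with stable tangent bundle $TX-L^d$. We call $D$ \emph{symplectic} if it has a compatible symplectic form. Hypersurfaces of degree $1$ exist for $n\ge2$, since the components of a zero set can be joined by tubes. By changing the section in a small ball, we can replace $D$ by $D\#(S^p\times S^{2n-2-p})$.

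If $f$ is a section of $L^\ell$ transverse to zero and $e$ divides $\ell$, then
$$X_e(f)=\{w\in L^{\ell/e}\mid w^e=f\}$$
is an $e$-fold cover of $X$ branched along $f^{-1}(0)$. As a zero set in the total space of $L^{\ell/e}$, it has stable tangent bundle $TX+L^{\ell/e}-L^{\ell}$, pulled back from $X$. The induction rests on the following observation.

\begin{lemma}\label{lem:cyclic}
Let $D\subset X$ be a hypersurface of degree $1$, and let $f$ be a section of $L^\ell|_D$ transverse to zero. Then the formal manifold $D_\ell(f)$ embeds in $X$ as a hypersurface of degree $\ell$.
\end{lemma}
\begin{proof}
Let $s$ be the section defining $D$. Identify a tubular neighborhood of $D$ with a neighborhood of the zero section in $L|_D$, so that $s$ is the tautological section. Pull $f$ back to this neighborhood and cut it off. For small $\epsilon>0$, the zero set of $s^\ell-\epsilon f$ is $D_\ell(\epsilon f)\cong D_\ell(f)$. It is connected, because $D$ is connected and $f$ has a zero. The stable complex structures agree since $TX=TD+L$ along $D$.
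\end{proof}

We next fix a model for the singularities. Let $B$ be the $2n$-ball.

\begin{lemma}\label{lem:model}
For each $n\ge 2$ there are an overtwisted contact sphere $S=\partial B$, a Weinstein cobordism $C$ obtained by attaching $n$-handles to $S$, a Weinstein filling $F$ of the convex end of $C$, and an extension of the stable complex structure of $C$ over $B$, with the following properties. The complex bundle $TC$ is stably trivial, and:
\begin{enumerate}[(a)]
\item if $n\ge 3$, then $B\cup C\cong F$ as stably complex manifolds relative to the boundary, and $\delta(B)=0$;
\item if $n=2$, then $F$ is the standard ball, $B\cup C$ is a punctured $S^2\times S^2$, and $\delta(B)=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $n\ge 3$, let $F$ be the disc cotangent bundle of $S^n$. It has trivial tangent bundle, and it is the union of a standard ball $B$ and one $n$-handle. Let $\Lambda_0\subset\partial F$ be the belt sphere of the handle. There is a loose Legendrian sphere $\Lambda_1$ formally isotopic to $\Lambda_0$; see \cite{Mur} and \cite[Chapter 7]{CE}. Let $S$ be the result of contact $(+1)$-surgery on $\Lambda_1$. It is overtwisted by \cite[Theorem 1.1]{CMP}. It is also the concave end of a Weinstein cobordism $C$ to $\partial F$ with one $n$-handle, whose belt sphere is $\Lambda_1$. As an almost complex manifold relative to its convex end, such a cobordism depends only on the formal isotopy class of the belt sphere. So $C\cong F\setminus \operatorname{int}B$, and this gives (a).

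For $n=2$, let $S$ be the overtwisted $3$-sphere supported by the open book with annular page and monodromy the negative Dehn twist. The core of a page is a Legendrian unknot with Thurston--Bennequin invariant $1$ and rotation number $0$. Attach Weinstein handles along the cores of two pages to obtain $C$. The monodromy becomes the positive Dehn twist, so the convex end is the standard sphere. The attaching link is a Hopf link with both framings $0$, so $B\cup C$ is a punctured $S^2\times S^2$. The rotation numbers vanish, so $c_1(C)=0$. Finally $\delta(C)=0$, and $\delta(B\cup C)=1$ by \eqref{eq:defect}.
\end{proof}

A \emph{conical form} on a formal manifold $X$ consists of finitely many disjoint copies of $B$ in $X$ and a symplectic form on the complement $P$ of their interiors. We require that the form represents $a|_P$, that each component of $\partial P$ is concave with contact structure $S$, and that the stable complex structures on $P$ and on the balls combine to give that of $X$. Such forms come from the following $h$-principle.

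\begin{theorem}[{\cite[Theorem 1.1]{EM}}]\label{thm:EM}
Let $E$ be a connected cobordism of dimension $2n\ge4$ between non-empty closed contact manifolds, with an almost complex structure that agrees with the contact structures along the boundary. Suppose that the concave end is overtwisted and, if $n=2$, that the convex end is overtwisted too. Then $E$ is a Liouville cobordism between the given contact manifolds, in the given homotopy class relative to the boundary.
\end{theorem}

\begin{lemma}\label{lem:conical}
Suppose that a formal manifold $X$ contains a symplectic hypersurface. If $n\ge 3$ and $\delta(X)=0$, then $X$ has a conical form with one ball. If $n=2$, then a stabilization of $X$ has a conical form.
\end{lemma}
\begin{proof}
Let $(D,\omega_D)$ be the hypersurface and $d$ its degree. Let $Y$ be the circle bundle of $L^d|_D$, with Boothby--Wang form $\alpha_D$ satisfying $\rd\alpha_D=\omega_D$. The form $\rd\big((1-|w|^2)\alpha_D\big)$ extends over the zero section. It makes a tubular neighborhood $N$ of $D$ symplectic, with concave boundary $Y$ and with the stable complex structure of $X$.

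For $n\ge 3$, let $E$ be the complement of $N$ and of one copy of $B$. Then $\delta(E)=\delta(X)=0$, so Theorem \ref{thm:EM} makes $E$ a Liouville cobordism from $S$ to $Y$.

For $n=2$, attaching the handles of $C$ to the second summand of $Y\#S$ gives a Weinstein cobordism $E_1$ from $Y\#S$ to $Y$. As a stably complex manifold, $E_1$ is $([0,1]\times Y)\#(S^2\times S^2)$. So $N\cup E_1$ embeds in $X\#r(S^2\times S^2)$ for every $r\ge1$. Let $E_0$ be the complement of $N\cup E_1$ and of $m$ copies of $B$. Then $\delta(E_0)=\delta(X)+r-m$, which vanishes for suitable $r,m\ge1$. Both ends of $E_0$ are overtwisted, so Theorem \ref{thm:EM} applies to it. Put $E=E_0\cup E_1$.

In both cases, scale down the Liouville form of $E$ and glue $E$ to $N$ along a piece of the symplectization of $Y$. The resulting form has a primitive on the complement of $D$ that equals $(1-|w|^2)\alpha_D$ near $D$. Its class is therefore $\frac1d PD[D]=a$.
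\end{proof}

Now fix a conical form $\omega$ on $X$, where $n\ge2$. Until the end of the proof of Lemma \ref{lem:section} we multiply $\omega$ by $2\pi$, so that $L|_P$ has a unitary connection of curvature $-i\omega$. Attach the negative half of the symplectization of $S$ to each boundary component. After rescaling a contact form $\alpha$ on $S$ and moving $\partial P$, each end has the form $(0,5]\times S$, with
$$\omega=\rd\lambda,\qquad \lambda=r\alpha,\qquad \partial P=\{r=1\}.$$
The ends are simply connected, so we can trivialize $L$ over them with $\nabla=\rd-i\lambda$.

Let $\Lambda^+\subset S$ be the attaching link of $C$, and let $\Lambda^-$ be a disjoint copy obtained by a small Reeb push-off. Each component $\Lambda$ of $\Lambda^\pm$ is null-homotopic in $S$. So the cylinder $(0,3]\times\Lambda$ extends to a map of a disc whose remaining part lies in $(3,5)\times S$. The differential of the cylinder extends over this disc as a formal Lagrangian immersion. Indeed, the obstruction in $\pi_{n-1}(U(n))=\pi_{n-1}(U)$ is the clutching function of $TC$ on the sphere formed by the core of the handle and a null-homotopy of $\Lambda$, and $TC$ is stably trivial. By the relative $C^0$-dense $h$-principle of Gromov and Lees \cite[Chapter 16]{EMi}, we can take the disc to be a Lagrangian immersion.

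Doing this in every end, we obtain finitely many immersed Lagrangian discs $\Delta_j$, which are cylinders in $\{r\le3\}$. Put $\epsilon_j=\pm1$ according to whether $\Delta_j$ ends on $\Lambda^+$ or on $\Lambda^-$. After a small perturbation, the only singularities of $\bigcup_j\Delta_j$ are transverse double points in $\{r>3\}$.

Choose a compatible almost complex structure $J$ with two properties. On $\{r\le3\}$ it is cylindrical, that is, it is independent of $r$, preserves $\xi=\ker\rd r\cap\ker\alpha$, and sends $r\partial_r$ to the Reeb field. Near each double point it is standard in a Darboux chart in which the two branches are $\R^n$ and $i\R^n$. Let $g$ be the associated metric. We write $\rd^c\psi=-\rd\psi\circ J$, so that $\rd\psi+i\,\rd^c\psi$ has type $(1,0)$, and $\lambda=\rd^cr$ on $\{r\le3\}$.

Derivatives of sections of $L^\ell$ are measured with the metric $\ell g$. A sequence of sections $s=s_\ell$ of $L^\ell$ is \emph{asymptotically holomorphic} if, uniformly near $P$,
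$$|s|+|\nabla s|+|\nabla^2s|=O(1),\qquad |\dbar s|+|\nabla\dbar s|=O(\ell^{-1/2}).$$
A section $s$ is \emph{$\eta$-transverse along} a submanifold $Z$ if $\nabla s|_{TZ}$ has a right inverse of norm at most $1/\eta$ at every point of $Z$ where $|s|<\eta$.

\begin{theorem}[\cite{Don,Aur,Moh}]\label{thm:transverse}
Let $Z\subset P$ be a closed real hypersurface, let $s_0$ be an asymptotically holomorphic sequence, and let $\epsilon>0$. There are $\eta>0$ and an asymptotically holomorphic sequence $s$ with $|s-s_0|\le\epsilon$ that is $\eta$-transverse along both $P$ and $Z$ for all large $\ell$.
\end{theorem}

The statement for $P$ is due to Donaldson and Auroux, and the one for $Z$ to Mohsen. They can be applied one after the other, because transversality is a $C^1$-open condition. The perturbations are sums of local sections centered on the compact set in question, so the ambient manifold need not be closed.

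\begin{lemma}\label{lem:section}
For all large even $\ell$, there is a section $f$ of $L^\ell$ over $P$ with the following properties.
\begin{enumerate}[(i)]
\item $\RE f>0$ near $\partial P$. The zero set $H$ of $f$ is disjoint from the discs, and $|\dbar f|<|\partial f|$ along $H$. In particular, $H$ is a closed symplectic submanifold.
\item There are smooth functions $w_j:\Delta_j\to\C^*$ with $w_j^2=f$ and with $\epsilon_j\RE w_j>0$ near $\partial P$, which take opposite values at the two preimages of each double point.
\item $P$ is obtained from a tubular neighborhood of $H$ by attaching handles of index at least $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: a section along the discs.} Let $h_j$ be the primitive of $\lambda|_{\Delta_j}$ that vanishes on the cylindrical part. Choose functions $\theta_j:\Delta_j\to\R$, depending on $\ell$, that vanish on the cylindrical part and are constant near the preimages of double points, such that
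\begin{equation}\label{eq:phase}
\epsilon_j\,e^{i(\ell h_j+\theta_j)(x)/2}=-\epsilon_{j'}\,e^{i(\ell h_{j'}+\theta_{j'})(x')/2}
\end{equation}
whenever $x\in\Delta_j$ and $x'\in\Delta_{j'}$ are the two preimages of a double point. For this, choose one preimage of each double point, and take a sum of fixed bump functions at these points with coefficients in $[0,4\pi)$. All derivatives of $\theta_j$ are then bounded in the metric $g$, uniformly in $\ell$.

On a thin immersed tubular neighborhood of $\Delta_j$, let $\rho$ be the distance to $\Delta_j$ and put $\psi_j=\rho^2/2$. Since $\Delta_j$ is Lagrangian, $\rd\rd^c\psi_j=\omega$ at the points of $\Delta_j$. The homotopy formula for the radial retraction therefore gives an extension of $h_j$ with
$$\lambda-\rd h_j=\rd^c\psi_j+O(\rho^2).$$
Extend $\theta_j$ by the same retraction, and set
$$u_j=\exp\big(-\ell\psi_j+i\ell h_j+i\theta_j\big).$$
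Then
$$\nabla u_j=\big(-\ell(\rd\psi_j+i\,\rd^c\psi_j)+O(\ell\rho^2)+i\,\rd\theta_j\big)u_j$$
in the metric $g$. The first term has type $(1,0)$, and $|u_j|=e^{-\ell\rho^2/2}$, so $u_j$ is asymptotically holomorphic. Multiply $u_j$ by a fixed cut-off function of $\rho$, and let $s_0$ be the sum of the resulting sections over all branches of all discs. We take the cut-off so thin that its support meets another branch only inside the Darboux charts at the double points.

In such a chart, with coordinates $x+iy$, the functions $\psi$ of the two branches are $|y|^2/2$ and $|x|^2/2$. Their $\rd^c$ are $-y\,\rd x$ and $x\,\rd y$, and the error term $O(\rho^2)$ vanishes. So the two functions $h$ differ by $x\cdot y$ plus a constant, and $x\cdot y=0$ on both branches. By \eqref{eq:phase}, the two sections $u$ agree at the double point. Their ratio is therefore real and positive on both branches. It follows that $s_0/u_j$ is real and at least $1$ on $\Delta_j$.

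Apply Theorem \ref{thm:transverse} with $Z=\{r=2\}$ and $\epsilon=1/2$, and call the result $s$. Then $\RE(s/u_j)\ge1/2$ on $\Delta_j$. Since $\xi$ has codimension one in $TZ$, transversality along $Z$ implies
\begin{equation}\label{eq:Levi}
|s|+\big|\nabla s|_\xi\big|\ge\eta\qquad\text{on }Z.
\end{equation}

\emph{Step 2: a section along the boundary.} On each end, put $\sigma=\beta(r)e^{-\ell(r-2)}$, where the cut-off function $\beta\geq 0$ equals $1$ for $r\le5/2$ and $0$ for $r\ge3$. For $r\le 5/2$ we have
$$\nabla\sigma=-\ell(\rd r+i\lambda)\sigma .$$
So in this region $\dbar\sigma=0$, $\nabla\sigma|_\xi=0$, and $|\nabla\sigma|\ge c\,\ell^{1/2}|\sigma|$ for a constant $c>0$. For $r\ge5/2$, the section $\sigma$ and its derivatives are exponentially small. Define $f=s+\sigma$. Although $f$ is not bounded uniformly in $\ell$, it satisfies
\begin{equation}\label{eq:dbar}
|\dbar f|+|\nabla\dbar f|=O(\ell^{-1/2}).
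\end{equation}
We claim that, for large $\ell$,
\begin{equation}\label{eq:lower}
|f|+|\nabla f|\ge\eta/2\qquad\text{on }P .
\end{equation}
There are three cases.
\begin{itemize}
\item Where $|\sigma|\ge\ell^{-1/4}$, we have $|\nabla f|\ge c\,\ell^{1/4}-O(1)$.
\item Where $|\sigma|\le\ell^{-1}$, we have $|\sigma|+|\nabla\sigma|=O(\ell^{-1/2})$, and the claim follows from the transversality of $s$ along $P$.
\item The remaining points satisfy $|r-2|\le\ell^{-1}\log\ell$, so their distance to $Z$ in the metric $\ell g$ tends to $0$. There $|f-s|\le\ell^{-1/4}$ and $\nabla f|_\xi=\nabla s|_\xi$. The claim follows from \eqref{eq:Levi} and the bounds on $\nabla s$ and $\nabla^2s$.
\end{itemize}
By \eqref{eq:dbar} and \eqref{eq:lower}, $|\dbar f|<|\partial f|$ along $H$. Near $\partial P$ the term $\sigma$ dominates, so $\RE f>0$ there. On the part of $\Delta_j$ where $\sigma\ne0$ we have $u_j=1$ and $\sigma>0$. Hence $\RE(f/u_j)\ge1/2$ on all of $\Delta_j$. This proves (i). For (ii), use the principal square root to define
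$$w_j=\epsilon_j\,e^{i(\ell h_j+\theta_j)/2}\sqrt{f/u_j}.$$
At the two preimages of a double point, the values of $f/u_j$ agree and the factors in front are opposite, both by \eqref{eq:phase}.

\emph{Step 3: the complement.} We follow Donaldson's proof of the Lefschetz theorem \cite{Don}. The function $\tau=\log|f|$ tends to $-\infty$ along $H$. Its gradient points out of $P$ along $\partial P$, because $\sigma$ dominates there. At a critical point of $\tau$, the map $\nabla f$ has real rank at most one, so $|\partial f|=|\dbar f|$. Thus $|\nabla f|=O(\ell^{-1/2})$ by \eqref{eq:dbar}, and $|f|\ge\eta/4$ by \eqref{eq:lower}. On $P\setminus H$ we have
$$\rd^c\tau=\IM(\nabla f/f)-2\IM(\dbar f/f),\qquad \rd\IM(\nabla f/f)=-\ell\omega .$$
So $\rd\rd^c\tau=-\ell\omega+O(\ell^{-1/2})$ at the critical points, in the metric $\ell g$. There
$$\Hess\tau(v,v)+\Hess\tau(Jv,Jv)=\rd\rd^c\tau(v,Jv)<0\qquad\text{for }v\ne0 .$$
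This inequality persists under a $C^2$-small perturbation of $\tau$ to a Morse function. A subspace of dimension greater than $n$ contains a complex line, so the Hessian cannot be positive definite on it. All indices are therefore at least $n$, which proves (iii).
\end{proof}

\begin{lemma}\label{lem:cover}
Let $X$ be a formal manifold with a conical form, where $n\ge2$. For all large even $\ell$, there is a section $f$ of $L^\ell$, transverse to zero, such that the following holds for every even $e$ dividing $\ell$. The projection $X_e(f)\to X$ is $n$-connected, and:
\begin{enumerate}[(a)]
\item if $n\ge3$, then $X_e(f)$ has a compatible symplectic form;
\item if $n=2$, then $X_e(f)$ is a stabilization of a formal manifold $M$ that has a compatible symplectic form. Each of the punctured summands $S^2\times S^2$ projects into a ball of $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $f$ from Lemma \ref{lem:section}. By (i), it extends without zeros over the balls. Let $P_e\subset X_e(f)$ be the preimage of $P$. Its complement consists of $e$ copies of each ball.

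By (iii), $P$ is homotopy equivalent to $H$ with cells of dimension at least $n$ attached, and $P_e$ is obtained from $H$ by attaching the lifts of these cells. Let $P'$ be the union of $H$ and the $n$-cells. Choosing one lift of each $n$-cell gives a map $P'\to P_e$. This map is surjective on $\pi_i$ for $i<n$, since already $H\to P_e$ is. Its composition with the projection is the inclusion $P'\to P$, which is $n$-connected. Hence $P_e\to P$ is $n$-connected, and so is $X_e(f)\to X$.

Away from the ramification locus, give $P_e$ the pullback of $\omega$. We claim that every boundary component of $P_e$ is the concave end of an embedded copy of $C$, and that these copies are disjoint from each other and from the ramification locus.

First let $e=2$. Over each component of $\partial P$ lie two components $S^\pm$ of $\partial P_2$, on which $\pm\RE w>0$. The function $w_j$ is a lift of $\Delta_j$ to $P_2$. By (ii), these lifts are embedded and pairwise disjoint, and those with $\epsilon_j=\pm1$ end on $S^\pm$ along the link $\Lambda^\pm$. By the Lagrangian neighborhood theorem, a thin neighborhood of the union of $S^\pm$ with its discs is the cobordism obtained by attaching Weinstein handles along $\Lambda^\pm$. Up to scaling and Weinstein homotopy, this is $C$. For general $e$, the map $w\mapsto w^{e/2}$ from $P_e$ to $P_2$ is an unbranched covering away from the ramification locus. Since $C$ is simply connected, the claim follows by taking preimages. Note that each copy of $C$ projects into an end of $P$.

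Because $H$ is symplectic, the pullback of $\omega$ becomes symplectic after adding an exact form supported in an arbitrarily small neighborhood of the ramification locus \cite[Lemma 1]{Gom98}. This does not affect the copies of $C$. The new form induces the stable complex structure of $X_e(f)$. Indeed, near the ramification locus the cover is modeled on the $e$-th power map $L^{\ell/e}|_H\to L^\ell|_H$, where both structures are $TH\oplus L^{\ell/e}$. Elsewhere both are pulled back from $P$.

Now remove the copies of $C$ from $P_e$. Each new boundary component is concave and contactomorphic to $\partial F$, so we can glue in a rescaled copy of $F$. The result is a closed symplectic manifold $M$. Smoothly, it is obtained from $X_e(f)$ by replacing each copy of $B\cup C$ by $F$. Since $F$ is exact and $H^1(\partial F;\R)=0$, the symplectic class is the pullback of $a$. The two cases now follow from the two cases of Lemma \ref{lem:model}.
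\end{proof}

It remains to find symplectic hypersurfaces. In low dimensions we use the following surgery. Let $n\in\{2,3\}$, let $D\subset X$ be a hypersurface, and let $S^{n-1}\times\DD^{n-1}\subset D$ lie in a ball of $X$. It has a neighborhood $S^{n-1}\times\DD^{n-1}\times\DD^2$ in $X$ on which the defining section is the last coordinate. Replace this neighborhood by $\DD^n\times\partial(\DD^{n-1}\times\DD^2)$, and extend the section as the last coordinate. The new zero set is the result of surgery on $D$. The sphere $S^{n-1}$ is unknotted in the ball, so the new ambient manifold is a stabilization of $X$ provided that the framing of the ball extends stably over the trace of the surgery. For $n=3$ this is automatic, since $\pi_2(SO)=0$. For $n=2$, the ball and the section induce a spin structure on the part of $D$ inside the ball, and the condition is that it bounds on the surgery curve. The same applies to several disjoint spheres at once.

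\begin{lemma}\label{lem:hypersurface}
Let $X$ be a formal manifold of dimension $2n$. If $n\ge4$, then $X$ contains a symplectic hypersurface. If $n=2$ or $n=3$, then a stabilization of $X$ does.
\end{lemma}
\begin{proof}
We use induction on $n$. Let $D\subset X$ be a hypersurface of degree $1$.

Let $n=2$. After adding handles to $D$, we may assume $\delta(D)=-t\le0$. Choose a section $f$ of $L^\ell|_D$ with $\ell\langle a^2,[X]\rangle$ positive simple zeros, all inside one disc. By Lemma \ref{lem:cyclic}, $D_\ell(f)$ is a hypersurface of $X$, and the Riemann--Hurwitz formula gives $\delta(D_\ell(f))=-\ell t$. The part of $D_\ell(f)$ over the disc lies in a ball of $X$. Its genus is at least $(\ell-1)(\ell-2)/2$, which exceeds $\ell t$ for large $\ell$. A connected spin surface of genus $\gamma$ contains $\gamma-1$ disjoint curves with connected complement on which the spin structure bounds. Perform the surgery above on $\ell t$ such curves. We obtain a hypersurface with $\delta=0$ in a stabilization of $X$. Any area form on it with the right total area is compatible.

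Let $n=3$. Stabilizations of $D$ can be realized inside $X$. So by the case $n=2$ and Lemma \ref{lem:conical}, we may assume that $D$ has a conical form. Apply Lemma \ref{lem:cover}(b) to $D$ with $e=\ell$. By Lemma \ref{lem:cyclic}, $X$ contains a hypersurface $M\#r(S^2\times S^2)$, where $M$ has a compatible symplectic form and each punctured summand lies in a ball of $X$. Perform the surgery above on one factor $S^2$ of each summand. This realizes $M$ as a hypersurface in a stabilization of $X$. The induced stable complex structure is unchanged on the $2$-skeleton of $M$, so the hypersurface is symplectic.

Let $n\ge4$. By induction, $D$ contains a symplectic hypersurface, after a stabilization inside $X$ if $n=4$. Away from that hypersurface, add summands $S^1\times S^{2n-3}$ or $S^2\times S^{2n-4}$ to $D$ until $\delta(D)=0$; this is possible by \eqref{eq:defect}. Since $\dim D\ge6$, Lemma \ref{lem:conical} gives a conical form on $D$. By Lemma \ref{lem:cover}(a) with $e=\ell$, some $D_\ell(f)$ has a compatible symplectic form. By Lemma \ref{lem:cyclic}, it is a hypersurface of $X$.
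\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $L$ with $c_1(L)=a$. If $n\ge4$, then $X$ contains a symplectic hypersurface by Lemma \ref{lem:hypersurface}. Since $X$ is almost complex, $\delta(X)=0$, so $X$ has a conical form by Lemma \ref{lem:conical}. Apply Lemma \ref{lem:cover} with $\ell=2k$ and $e=2$. The cover has stable tangent bundle $TX+L^k-L^{2k}$, which gives the formula for $c_1$.

If $n=3$, a stabilization of $X$ contains a symplectic hypersurface. Change $c_3$ inside a ball disjoint from the hypersurface so that $\delta=0$, and continue as before. If $n=2$, Lemmas \ref{lem:hypersurface} and \ref{lem:conical} give a conical form on a stabilization of $X$, whatever the value of $\delta(X)$, and we conclude by Lemma \ref{lem:cover}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homotopy}]
After rescaling, $a$ is the first Chern class of a line bundle $L$ on $K$. Rational framed bordism is rational homology, so a positive multiple of $z$ is represented by a map $X\to K$ from a closed stably framed manifold. By framed surgery below the middle dimension \cite[Theorem 1.2]{Wall}, we may assume that this map is $n$-connected. It remains so under stabilization.

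If $n=2$, apply Theorem \ref{thm:main}(3) to $X$. By Lemma \ref{lem:cover}(b), the summands $S^2\times S^2$ of the cover project into balls. So the projection factors up to homotopy through a map from $M$, which is $2$-connected and has degree $2$. Composing with the map to $K$ gives $\varphi$.

If $n\ge3$, we first make $X$ almost complex. The bundles $L^j$ and $L^{-j}$ are isomorphic as real bundles, so $X$ has a stable complex structure with stable tangent bundle $L^{-j}-L^{j}$. Its total Chern class is $(1-ja)/(1+ja)$, hence
$$\delta(X)=\tfrac12\chi(X)-(-j)^n\langle a^n,[X]\rangle .$$
For large $j$ we have $(-1)^n\delta(X)<0$. By \eqref{eq:defect}, a stabilization of $X$ has $\delta=0$ and is thus almost complex. Apply Theorem \ref{thm:main} to it, and compose the cover with the map to $K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) There is a finite connected complex $K$ with $H^*(K;\Q)=A$; when $A^1=0$ this is due to Quillen and Sullivan \cite{Sul}. Apply Theorem \ref{thm:homotopy} with $z$ a generator of $H_{2n}(K;\Q)$ of the right sign. The map $\varphi^*$ is bijective in degrees below $n$. It is injective in all degrees, because $A$ satisfies Poincar\'e duality and $\varphi_*[M]\ne0$. In degrees above $n$, the two sides have the same dimension by duality.

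(2) Take for $K$ the wedge of $\mathbb{CP}^n$ with suitable spheres, and $z=[\mathbb{CP}^n]$.

(3) If $\omega$ vanishes on $\pi_2(M)$, then $[\omega]$ is pulled back from a class $a\in H^2(\pi_1(M);\R)$, and $a^n\ne0$. Conversely, suppose $a^n\ne0$, and choose $z\in H_{2n}(G;\Q)$ with $\langle a^n,z\rangle>0$. Since $H^2(G;\Q)$ is finite dimensional, we may perturb $a$ to a rational class. Take a $K(G,1)$ with finite $2$-skeleton, and let $K$ be a finite subcomplex that contains the $2$-skeleton and carries $z$. Theorem \ref{thm:homotopy} gives $M$ with $\pi_1(M)=G$ and with $[\omega]$ pulled back from $K(G,1)$. Hence $\omega$ vanishes on $\pi_2(M)$.
\end{proof}

\end{document}
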